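# On the boundary of the range of the voter model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be the set of sites that ever hold opinion 1 in the voter model on $\mathbb Z^3$ started from a single 1. We prove that a distant site $x$ lies on the boundary of $R$ with probability asymptotic to $c|x|^{-p}$, where $p=(1+\sqrt{17})/2$. We then show that the rescaled counting measure on this boundary converges to the boundary local time of super-Brownian motion. This establishes, for the three-dimensional voter model, a description of the interface proposed by Mytnik and Perkins. The same estimates give the predicted decay of cluster densities for coalescing random walks fed by a point source. They also give the exact hitting asymptotics of the voter model in $\mathbb Z^4$, whose order was conjectured by Merle.

## 1 Introduction and main results

### 1.1 Introduction

In the voter model on $\mathbb Z^d$, each site holds opinion 0 or 1 and, at rate one, adopts the opinion of a uniformly chosen neighbour. Let $\eta_t$ be the set of sites with opinion 1, and let $\mathsf P_x$ be the law with $\eta_0=\{x\}$. The process dies out almost surely. Its local time, range and boundary are
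$$\ell(z)=\int_0^\infty 1(z\in\eta_t)\,dt,\qquad R=\{\ell>0\},\qquad \partial R=\{z\notin R: z\text{ has a neighbour in }R\}.$$
Write $\gamma=\gamma_d$ for the probability that simple random walk never returns to its starting point.

Rescaled voter models converge to super-Brownian motion (SBM) [CDP00, BCL01], and their ranges converge in the Hausdorff metric [HP20]. Let $\mathbb N_x$ be the canonical measure of SBM in $\mathbb R^3$ with generator $\Delta/2$ and branching rate one. Let $L^x$ be its total local time and $\mathcal R$ its range. Put
$$p=\frac{1+\sqrt{17}}2,\qquad F_\lambda(l)=\lambda^{p-1}le^{-\lambda l},\qquad \mathcal L^\lambda(dx)=F_\lambda(L^x)\,dx .$$
Thus $p(p-1)=4$ and $2.56<p<2.57$. This exponent goes back to Abraham and Werner [AW97].

**Theorem 1.1** ([MP19, HMP20, H20]). *$\mathbb N_0$-a.e., $\partial\mathcal R$ has Hausdorff dimension $5-p$. There is a finite nonzero random measure $\mathcal L$ with support $\partial\mathcal R$ such that $\mathcal L^\lambda(\phi)\to\mathcal L(\phi)$ in $L^2(\mathbb N_0)$ as $\lambda\to\infty$, for every $\phi\in C_c(\mathbb R^3\setminus\{0\})$.*

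The measure $\mathcal L$ is Hong's *boundary local time*. Mytnik and Perkins [MP19, Section 1] proposed that the boundary of SBM should describe the interfaces of particle systems converging to it, among which they list the voter model. They noted that this requires an interchange of limits. The invariance principles do not provide it, since $\partial R$ is determined at the lattice scale, where the voter model is far from a branching process.

The closest result for the voter model is Merle's asymptotic formula for $\mathsf P_0(x\in R)$ in $d=2,3$ [M08]. For systems with independent branching, see [BHJ23] on hitting probabilities and [LG26] on avoidance probabilities. We know of no earlier determination of the size of $\partial R$ for the voter model in dimension three.

**Convention on constants.** The letters $c,C$ denote positive constants that may vary between occurrences. We write $\mathcal E(r)$ for a possibly random quantity with $E|\mathcal E(r)|\le C_kr^{-k}$ for every $k$. An event of probability $\mathcal E(r)$ is called *negligible*.

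**Notation.** Sets are identified with their indicators, and $\langle f,g\rangle=\sum_xf(x)g(x)$. We write $[x]$ for the coordinatewise integer part, and $N(z)$ for the set consisting of $z$ and its neighbours.

### 1.2 Main results

**Theorem 1.2.** *Let $d=3$. There is a constant $c_*>0$ such that $|x|^p\,\mathsf P_0(x\in\partial R)\to c_*$ as $|x|\to\infty$.*

Let $K>0$ be the constant in [H20, Theorem 1.8], so that $\mathbb N_0[\mathcal L(dz)]=K|z|^{-p}dz$. Define
$$L_n^x=\frac{\ell([nx])}{18\gamma n},\qquad b_n(z)=\frac{K\,n^{p-2}}{6\gamma c_*}\,1([nz]\in\partial R),\qquad \mathcal L_n(dz)=b_n(z)\,dz .$$

**Theorem 1.3.** *Let $d=3$ and $x_0,x_1,\dots,x_k\in\mathbb R^3\setminus\{0\}$. The law of $(L_n^{x_1},\dots,L_n^{x_k},\mathcal L_n)$ under $\mathsf P_0(\cdot\mid[nx_0]\in R)$ converges to the law of $(L^{x_1},\dots,L^{x_k},\mathcal L)$ under $\mathbb N_0(\cdot\mid L^{x_0}>0)$. Here finite measures carry the weak topology. In particular,*
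$$n^{-(9-\sqrt{17})/2}\,|\partial R|\ \Longrightarrow\ \frac{6\gamma c_*}{K}\,\mathcal L(\mathbb R^3)\in(0,\infty).$$

In dimension four, Merle [M08] proved a lower bound of order $(|x|^2\log|x|)^{-1}$ for the hitting probability and conjectured a matching upper bound.

**Theorem 1.4.** *Let $d=4$. Then $|x|^2\log|x|\ \mathsf P_0(x\in R)\to 1/(4\gamma_4)$ as $|x|\to\infty$.*

We do not treat $d=2$, where the interaction carries logarithmic corrections.

The proof of Theorem 1.3 follows the method of Hong [H20]. A boundary observable is a derivative, or a difference, of solutions of a quadratic equation, so it solves the linearized equation. An $h$-transform with $h=|x|^{-p}$ gives its exact asymptotics. Exact asymptotics for mixed second moments then show that two different approximations of the boundary agree in $L^2$.

For the voter model there is no closed equation. We close it approximately, by the pair approximation of van den Berg and Kesten [BK00, BK02], from whom we also take the use of Reimer's inequality. Two further estimates are needed. The error in the linearized equation must be small *relative to its solution* (Proposition 2.3). Also, two rare populations must decorrelate, although the available bound on the fluctuations of the surrounding population exceeds their densities (Lemma 8.1).

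### 1.3 An alternate model

Inject particles of mass one at the origin of $\mathbb Z^3$ at rate $\lambda\in(0,\infty)$. Let them perform rate-one simple random walks and merge on meeting, with masses adding. Let $c_k(x)$ be the stationary probability that $x$ holds a cluster of mass $k$. Aggregation with a point source was studied in [CRL89], and Krapivsky [K24] derived the monomer exponent $(1+\sqrt{17})/2$ from rate equations. We prove this exponent for the particle system.

**Theorem 1.5.** *For each $k\ge1$, $|x|^pc_k(x)$ converges to a limit in $(0,\infty)$ as $|x|\to\infty$.*

**Organization of the paper.** Section 2 sets up duality and states the approximate equations. Section 3 proves Theorems 1.2, 1.4 and 1.5. Section 4 states the two-point results, and Section 5 deduces Theorem 1.3 from them. The deferred proofs occupy Sections 6–8.

## 2 Duality and the local equations

Let $d\in\{3,4\}$ and $q(a,b)=1(a\sim b)/2d$. Let $\mathcal G=q-I$, and let $P_t=e^{t\mathcal G}$ have kernel $p_t\le Ct^{-3/2}$. The local limit theorem [LL10, Theorem 2.5.6] gives, for $0\le f\le1$,
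$$P_{t'}f(x')=(1+O(t^{-1/10}))P_tf(x)+\mathcal E(t)\quad\text{if }|x-x'|\le t^{3/10},\ |t-t'|\le t^{1/2}.\tag{2.1}$$
We also use the standard *difference estimate*: if $|f|\le M$ and $|\mathcal Gf|\le Mr^{-2}$ on a ball of radius $r$, then the nearest-neighbour differences of $f$ at its centre are $O(M/r)$.

Place arrows from $a$ to $b$ at the times of independent Poisson processes on $\mathbb R$ of rates $q(a,b)$. Particles follow the arrows, and so perform coalescing walks. Let $(\mathcal F_t)$ be the filtration generated by the arrows and by the births defined below. Write $(y,s)\to(x,t)$ if a particle at $y$ at time $s$ is at $x$ at time $t$. Then $\{y:(y,-t)\to(x,0)\}$, $t\ge0$, is a voter model started from $\{x\}$.

A *source* is a finitely supported function $\beta:\mathbb Z^d\to[0,\infty]$. Particles are born at $z$ at rate $\beta(z)$, and at all times if $\beta(z)=\infty$. The *cloud* $\xi_t$ is the set of occupied sites. It is stationary, with density
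$$u_\beta(x)=E\,\xi_t(x)=\mathsf E_x\big[1-e^{-\langle\beta,\ell\rangle}\big].\tag{2.2}$$

For $\beta\le\beta'$, couple the clouds so that $\xi\subset\xi'$, and put
$$u=u_\beta,\qquad u'=u_{\beta'},\qquad \chi=\xi'\setminus\xi,\qquad v=u'-u .$$
If $\beta=\infty1_{\{z\}}$ and $\beta'=\infty1_{N(z)}$, then $v(x)=\mathsf P_x(z\in\partial R)$.

Let $Z$ be a finite set containing the support of $\beta'$, and let $D(x)=1+\operatorname{dist}(x,Z)$. In this section and in Section 6, constants depend only on $d$ and $|Z|$. If $t\le Cr^{1.99}$ and $D(x)\ge cr$, the event that a particle born in the last $t$ time units is at $x$ is negligible. We will discard such *recent births* without further justification.

For a set $A$ of particles present at time 0, let $A_t$ be the set of their positions at time $t$.

**Lemma 2.1.** *(a) The variables $(\xi_t(x))_x$ are negatively associated. For deterministic $A,B$, the same holds for $(A_t(x))_x$ and for $(A_t(x)B_t(x))_x$.*

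*(b) For $t\le t'$, $\operatorname{Cov}(\xi_t(y),\xi_{t'}(x))\le u(y)p_{t'-t}(y,x)$.*

**Proof.** Restrict to a finite space-time box and discretize time, with an independent move and birth variable at each space-time point. Occupation of a site is certified by the variables along particle paths ending there. Paths ending at different sites at the same time are disjoint, because paths that meet coalesce. So increasing events depending on disjoint sets of sites occur disjointly whenever both occur. Reimer's inequality [R00] gives (a), and the inequalities survive the limit.

In (b), the two certificates are disjoint unless $(y,t)\to(x,t')$. That event is independent of $\xi_t(y)$. ∎

By (a), linear statistics of these fields with nonnegative weights obey the variance and Bernstein bounds for independent variables. Stationarity gives, off $Z$,
$$\mathcal Gu(a)=\sum_bq(a,b)E[\xi(a)\xi(b)],\qquad\text{so}\qquad 0\le\mathcal Gu(a)\le u(a)\max_{b\sim a}u(b).\tag{2.3}$$

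**Lemma 2.2.** *We have $u\le CD^{-2}$, with $C$ independent of $Z$. The nearest-neighbour differences of $u$ are $O(D^{-3})$.*

**Proof.** Let $u^t\le u$ be the density of particles born in the last $t$ time units. By [BG80], $\mathsf P_0(\eta_t\ne\emptyset)\le C/t$, so $u\le u^t+C/t$. Off $Z$ we have $\partial_tu^t\le\mathcal Gu^t$ and $u^0=0$.

Put $M(r)=\sup\{u(x):D(x)\ge r\}$. For $D(x)\ge2r$, stop a walk from $x$ when it has moved distance $r-1$. With $t=cr^2$ and $c$ small, this happens before time $t$ with probability at most $1/8$. Hence $M(2r)\le M(r)/8+Cr^{-2}$, which gives the first claim. The second follows from (2.3) and the difference estimate. ∎

The next result is proved in Section 6.

**Proposition 2.3.** *Let $\delta=1/50$. The following hold at every $x$ for which $D=D(x)$ is large enough.*

*(a) $\mathcal Gu=\gamma u^2+O(D^{-4-\delta})$.*

*(b) $\mathcal Gv=\big(\gamma(u+u')+O(D^{-2-\delta})\big)v+\mathcal E(D)$. Also $P_tv\le2v+\mathcal E(D)$ for $t=D^{3/2}$.*

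*(c) Let $\kappa=2\gamma u-C_0D^{-2-\delta}$, for a suitable constant $C_0$. If $A\subset\chi_0$ is $\mathcal F_0$-measurable and $D^{1.6}\le s\le D^{1.95}$, then*
$$P(x\in A_s\setminus\xi_s\mid\mathcal F_0)\le(1-s\kappa(x))P_sA(x)+\mathcal E(D).$$

## 3 Convergence of the mean measure

In this section the sources are fixed, constants may depend on them, and $\delta$ may be decreased. Recall that $\mathcal G$ acts on smooth functions as $\Delta/2d$, up to fourth derivatives.

**Lemma 3.1.** *Let $d=3$ and $\beta\ne0$. Then $u_\beta(x)=(3\gamma)^{-1}|x|^{-2}+O(|x|^{-2-\delta})$.*

**Proof.** By (2.3), $\mathcal Gu\le2u^2$ for large $|x|$. For small $c$, the function $c|x|^{-2}$ satisfies the reverse inequality. As $u>0$, the maximum principle gives $u\ge c|x|^{-2}$ for large $|x|$.

Let $\bar u=(3\gamma)^{-1}|x|^{-2}$. By Proposition 2.3(a),
$$\mathcal G(u-\bar u)=\gamma(u+\bar u)(u-\bar u)+O(|x|^{-4-\delta}),\qquad \gamma(u+\bar u)\ge(\tfrac13+c)|x|^{-2}.$$
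Decrease $\delta$ so that $(2+\delta)(1+\delta)/6<\frac13+c$. Then a large multiple of $|x|^{-2-\delta}$ is a barrier for $\pm(u-\bar u)$. ∎

**Proposition 3.2.** *Let $d=3$. Let $(\beta,\beta')$ be either $(\infty1_{\{0\}},\infty1_{N(0)})$ or $(\lambda1_{\{0\}},\lambda'1_{\{0\}})$ with $0<\lambda<\lambda'\le\infty$. Then $|x|^pv(x)$ converges to a limit in $(0,\infty)$.*

**Proof.** We first show that $v(x)\ge|x|^{-C}$ for large $|x|$. In the first case, $v(x)\ge u(x-e)-u(x)$ for each unit vector $e$. Averaging over $e$ gives $v\ge\mathcal Gu\ge c|x|^{-4}$.

It follows that $\mathsf P_x(e\in R,\,0\notin R)\ge c|x|^{-4}$ for some $e$. The flip rates give
$$\mathsf P_x(\ell(e)>M,\,0\notin R)\le e^{-M/6},\qquad \mathsf P_x(0<\ell(e)<\epsilon)\le\epsilon .$$
Hence $|x|^{-5}\le\ell(e)\le30\log|x|$ with probability at least $c|x|^{-4}$. In the second case, (2.2) therefore gives $v(x-e)\ge|x|^{-C}$. The last assertion of Proposition 2.3(b) transfers this bound to $v(x)$.

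The term $\mathcal E$ in Proposition 2.3(b) can now be absorbed. By Lemma 3.1,
$$\mathcal Gv=\big(\tfrac23|x|^{-2}+O(|x|^{-2-\delta})\big)v.\tag{3.1}$$
Since $p(p-1)=4$, the functions
$$h_\pm(x)=|x|^{-p}\big(1\mp C_1|x|^{-\delta}\big)$$
are respectively a supersolution and a subsolution of (3.1), for $C_1$ large and $|x|\ge r_0$. Thus any inequality $c_1h_-\le v\le c_2h_+$ on a shell $\{r\le|x|\le r+1\}$, $r\ge r_0$, extends to all $|x|\ge r$. In particular $v\asymp|x|^{-p}$.

By the difference estimate, $r^pv([rx])$ converges locally uniformly on $\mathbb R^3\setminus\{0\}$ along some sequence $r\to\infty$. The limit $f$ satisfies $\Delta f=4|x|^{-2}f$ and $f\asymp|x|^{-p}$. Its spherical harmonic coefficients of degree $j$ are combinations of $|x|^{-p_j}$ and $|x|^{p_j-1}$, where $p_j>0$ and $p_j(p_j-1)=4+j(j+1)$. The bound on $f$ forces $f=c|x|^{-p}$ with $c>0$.

So $|x|^pv\to c$ uniformly on a sequence of shells. Comparison with $h_\pm$ extends this to all $|x|\to\infty$. ∎

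**Proof of Theorems 1.2 and 1.5.** Theorem 1.2 is the first case of Proposition 3.2. By the second case,
$$|x|^p\,\mathsf E_x[e^{-\lambda\ell(0)};\ell(0)>0]\to B(\lambda)\qquad(\lambda>0),$$
with $B$ strictly decreasing. Convergence of Laplace transforms implies convergence of their derivatives. Since $c_k(x)=\mathsf E_x[e^{-\lambda\ell(0)}(\lambda\ell(0))^k/k!]$, we get $|x|^pc_k(x)\to(-\lambda)^kB^{(k)}(\lambda)/k!$. This is positive because $B$ is completely monotone and not constant. ∎

**Proof of Theorem 1.4.** Take $\beta=\infty1_{\{0\}}$, $t=\log|x|$ and $a=1/(4\gamma)$. In $\mathbb R^4$,
$$\Delta\big(|x|^{-2}f(t)\big)=|x|^{-4}(f''-2f').$$
As in Lemma 3.1, (2.3) gives $u\ge c|x|^{-2}/t$. Proposition 2.3(a) corresponds to the equation $f''-2f'=(2/a)f^2+O(e^{-\delta t})$.

Fix $\epsilon\in(0,1)$. There is a $t_0$ such that $f=(1+\epsilon)a/t+Bt^{-3/2}$ gives a supersolution on $t\ge t_0$ for every $B\ge0$. Choose $B$ so that it dominates $u$ on the inner boundary.

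Likewise, $f=(1-\epsilon)a/(t+Ct_0)$ gives a subsolution on $t\ge t_0$. It lies below $u$ on the inner boundary if $C$ is a large constant and $t_0$ is then taken large. Apply the maximum principle and let $\epsilon\downarrow0$. ∎

## 4 Second moment convergence

From now on $d=3$, except in Section 6. Put $\mathbb N^n=6\gamma n^2\,\mathsf P_0$.

For distinct $x_j\in\mathbb R^3$ and $\lambda_j\in(0,\infty]$, let
$$V(x)=\mathbb N_x\Big[1-\exp\Big(-\sum_j\lambda_jL^{x_j}\Big)\Big].$$
This function solves $\Delta V=V^2$ off the points $x_j$ [LG99, Chapter V]. It lies between the maximum and the sum of the one-point functions $V^{\lambda_j}(x-x_j)$. Moreover $V^\infty(x)=2|x|^{-2}$, and $V^\lambda(x)\sim\lambda/(2\pi|x|)$ as $x\to0$ for finite $\lambda$ [MP19, Section 2].

We use the following results of [H20].

**(H1)** (Propositions 3.2, 3.8 and 4.1.) We have $\mathbb N_x[F_\lambda(L^z)]\le C|x-z|^{-p}$, and $\mathbb N_x[F_\lambda(L^z)]\to K|x-z|^{-p}$ as $\lambda\to\infty$.

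**(H2)** (Lemmas 3.3 and 8.2, in differential form.) For $\lambda_1>0$ and $\lambda\ge0$, the function $f(x)=\mathbb N_x[F_{\lambda_1}(L^z)e^{-\lambda L^y}]$ solves $\frac12\Delta f=Vf$ off $\{z,y\}$. Here $V$ has parameters $\lambda_1,\lambda$ at $z,y$.

**(H3)** (Theorem 1.8 and Propositions 4.1, 4.2.) For $z_1\ne z_2$, let $V$ have parameter $\infty$ at both points. Define
$$KU_i(x)=\lim_{\lambda_1,\lambda_2\to\infty}\mathbb N_x\big[F_{\lambda_i}(L^{z_i})e^{-\lambda_{3-i}L^{z_{3-i}}}\big],\qquad W(x)=E_x\int_0^\infty (U_1U_2)(B_t)\,e^{-\int_0^tV(B_s)ds}\,dt,$$
where $B$ is Brownian motion. Then $W(x)\le C|z_1-z_2|^{2-p}\sum_i|x-z_i|^{-p}$ and
$$\mathbb N_0[\mathcal L(dz_1)\mathcal L(dz_2)]=K^2W(0)\,dz_1dz_2 .$$

By the Feynman–Kac formula and elliptic regularity, $W$ is smooth off $\{z_1,z_2\}$ and solves $\frac12\Delta W=VW-U_1U_2$ there.

The next three propositions are proved in Sections 7 and 8.

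**Proposition 4.1.** *Let $\beta=\sum_j\lambda_j(18\gamma n)^{-1}1_{\{[nx_j]\}}$. Then $6\gamma n^2u_\beta([nx])\to V(x)$, locally uniformly off the points $x_j$.*

**Proposition 4.2.** *Let $z\ne y$ and $\lambda\in(0,\infty]$, and let $V$ have parameters $\infty,\lambda$ at $z,y$. There is a unique solution $U^\lambda$ of $\frac12\Delta U=VU$ off $\{z,y\}$ such that $0\le U\le|x-z|^{-p}$ and $|x-z|^pU\to1$ at $z$. Locally uniformly off $\{z,y\}$:*

*(a) $\mathbb N_x[F_{\lambda_1}(L^z)e^{-\lambda_2L^y}]\to KU^\lambda(x)$ as $\lambda_1\to\infty$ and $\lambda_2\to\lambda$;*

*(b) $n^p\,\mathsf E_{[nx]}[1([nz]\in\partial R)e^{-\lambda L_n^y}]\to c_*U^\lambda(x)$.*

**Proposition 4.3.** *For distinct nonzero $z_1,z_2$,*
$$\limsup_n\mathbb N^n[b_n(z_1)b_n(z_2)]\le K^2W(0).$$
*For $z_1,z_2$ in a compact subset of $\mathbb R^3\setminus\{0\}$ and $n$ large, $\mathbb N^n[b_n(z_1)b_n(z_2)]\le C|z_1-z_2|^{2-p}$.*

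## 5 Proof of Theorem 1.3

Apply Proposition 4.1 with and without an infinite parameter at $x_0$, and subtract. This shows that the finite-dimensional laws of $L_n$ under $\mathbb N^n(\cdot\,;L_n^{x_0}>0)$ converge to those of $L$ under $\mathbb N_0(\cdot\,;L^{x_0}>0)$, for any $x_0\neq0$. The total masses also converge.

Fix $0\le\phi\in C_c(\mathbb R^3\setminus\{0\})$ and put $\mathcal L_n^\lambda(\phi)=\int\phi(y)F_\lambda(L_n^y)\,dy$. The function $F_\lambda$ is bounded and continuous, and vanishes at 0. By Lemma 2.2 and bounded convergence,
$$\mathbb N^n[\mathcal L_n^\lambda(\phi)^2]\to\mathbb N_0[\mathcal L^\lambda(\phi)^2].\tag{5.1}$$
Proposition 4.3, (H3) and the reverse Fatou lemma give
$$\limsup_n\mathbb N^n[\mathcal L_n(\phi)^2]\le\mathbb N_0[\mathcal L(\phi)^2].\tag{5.2}$$

By Proposition 4.2, the Laplace transforms $\mathbb N^n[b_n(z)e^{-\lambda L_n^y}]$ and $\mathbb N_0[F_{\lambda_1}(L^z)e^{-\lambda L^y}]$ have the same limit as $n\to\infty$ and $\lambda_1\to\infty$ respectively. The same is then true of their $\lambda$-derivatives. Thus
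$$\lim_n\mathbb N^n[b_n(z)F_\lambda(L_n^y)]=\lim_{\lambda_1\to\infty}\mathbb N_0[F_{\lambda_1}(L^z)F_\lambda(L^y)].$$
Integrate against $\phi(z)\phi(y)$. Use Fatou's lemma on the left, and (H1) and Theorem 1.1 on the right. This gives
$$\liminf_n\mathbb N^n[\mathcal L_n(\phi)\mathcal L_n^\lambda(\phi)]\ge\mathbb N_0[\mathcal L(\phi)\mathcal L^\lambda(\phi)].\tag{5.3}$$
Combining (5.1)–(5.3),
$$\limsup_n\mathbb N^n\big[(\mathcal L_n(\phi)-\mathcal L_n^\lambda(\phi))^2\big]\le\mathbb N_0\big[(\mathcal L(\phi)-\mathcal L^\lambda(\phi))^2\big]\xrightarrow[\lambda\to\infty]{}0.\tag{5.4}$$

The conditioned law in the theorem is at most $C\,\mathbb N^n$. Under it, $\mathcal L_n^\lambda(\phi)$ is uniformly bounded. Its joint moments with the variables $e^{-L_n^{x_j}}$ converge, by finite-dimensional convergence and Fubini's theorem. So $(L_n^{x_1},\dots,L_n^{x_k},\mathcal L_n^\lambda(\phi))$ converges in law. By (5.4), we may replace $\mathcal L^\lambda_n,\mathcal L^\lambda$ by $\mathcal L_n,\mathcal L$ in this convergence. As $\phi$ is arbitrary, the theorem holds for the vague topology on $\mathbb R^3\setminus\{0\}$.

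It remains to rule out mass near $0$ and $\infty$. Theorem 1.2 gives $\limsup_n\mathbb N^n[\mathcal L_n(|z|\le\epsilon)]\le C\epsilon^{3-p}$. Lemma 2.2, with an infinite source on a lattice sphere of radius $Mn$, gives $\mathbb N^n(R\not\subset B(0,Mn))\le CM^{-2}$. Weak convergence follows. ∎

## 6 Proof of Proposition 2.3

### 6.1 A pair estimate

**Lemma 6.1.** *Let $a\sim b$, let $r=D(a)$ be large, and let $t\in[r^{3/2}/2,\,2r^{3/2}]$. Let $A\subset\xi'_{-2t}$ be $\mathcal F_{-2t}$-measurable, and let $A_\tau$ be the set of positions of its particles at time $\tau$. Let $\psi_\tau$ be either $A_\tau$ or $A_\tau\setminus\xi_\tau$. Let $\zeta$ be either $\xi$ or $\xi'$, with density $u_\zeta$. Then, with $E'=E(\cdot\mid\mathcal F_{-2t})$,*
$$E'[\psi_0(a)\zeta_0(b)]=\gamma u_\zeta(a)\,E'[P_t\psi_{-t}(a)]+O(r^{-2-\delta})\,P_{2t}A(a)+\mathcal E(r).$$

**Proof.** Sites farther than $r/2$ from $a$ contribute $\mathcal E(r)$ to all sums below. For $y$ within that distance and $0\le f\le p_t(y,\cdot)\le Cr^{-9/4}$, Lemmas 2.1 and 2.2 and Bernstein's inequality give
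$$P\big(|\langle\zeta_\tau-u_\zeta,f\rangle|>r^{-2.1}\big)\le2e^{-cr^{0.05}}.\tag{6.1}$$

*Step 1: reduction to a sum over pairs.* Let $\Sigma$ count the pairs $(y,y')\in\psi_{-t}\times\zeta_{-t}$ with $(y,-t)\to(a,0)$ and $(y',-t)\to(b,0)$. Let $\Sigma_3$ count the triples of distinct sites $(y,y',y'')\in A_{-t}\times\xi'_{-t}\times\xi'_{-t}$ such that $y$ ends at $a$, $y'$ ends at $b$, and $y''$ ends in $\{a,b\}$. Apart from recent births,
$$0\le\Sigma-\psi_0(a)\zeta_0(b)\le\Sigma_3 .$$

Coalescing walks are independent until they meet. Hence, by (6.1), for distinct $y,y',y''$,
$$E'[A_{-t}(y)\xi'_{-t}(y')\xi'_{-t}(y'')]\le P_tA(y)\,P_t\xi'_{-2t}(y')\,P_t\xi'_{-2t}(y'')+\mathcal E(r)\le Cr^{-4}P_tA(y)+\mathcal E(r).$$
Consider a fixed path of duration $t$ with $J$ jumps. The probability that an independent walk meets it, summed over the starting points of that walk, is at most $1+t+J$. This follows from the invariance of counting measure. A walk makes more than $2t$ jumps with exponentially small probability. Summing over $y''$, then $y'$, then $y$, we obtain
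$$E'\Sigma_3\le Ctr^{-4}P_{2t}A(a)+\mathcal E(r).$$
This is within the stated error.

*Step 2: the sum over pairs.* Let $X,Y$ be independent walks from $a,b$, and let $T$ be their first meeting time. Put $f_y(y')=P(X_t=y,Y_t=y',T>t)$. By reversibility,
$$E(\Sigma\mid\mathcal F_{-t})=\sum_y\psi_{-t}(y)\langle\zeta_{-t},f_y\rangle,\qquad 0\le f_y\le p_t(a,y)\,p_t(b,\cdot).$$
Apply (6.1) to each $f_y/p_t(a,y)$, and use the difference bound of Lemma 2.2. This gives
$$E(\Sigma\mid\mathcal F_{-t})=u_\zeta(a)\,P(X_t\in\psi_{-t},T>t)+O(r^{-2.1})P_t\psi_{-t}(a)+\mathcal E(r),$$
where the probability refers to $X,Y$ only.

We have $P(T>\sqrt t)=\gamma+O(t^{-1/4})$. By the Markov property and (2.1), for any set $B$,
$$P(X_t\in B,T>\sqrt t)=(\gamma+O(t^{-1/10}))P_tB(a)+\mathcal E(r).$$
Outside a negligible event, $X$ makes at most $\log^2t$ jumps in each unit time interval of $[0,t]$. Given such a path, $p_\tau\le C\tau^{-3/2}$ shows that $Y$ meets it during $[\sqrt t,t]$ with probability $O(t^{-1/4}\log^2t)$. So the last display also holds with $T>t$ in place of $T>\sqrt t$.

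Finally $E'P_t\psi_{-t}\le P_{2t}A$, and the lemma follows. ∎

### 6.2 The three assertions

Put $r=D(x)$ and $t=r^{3/2}$.

**Proof of (a).** Take $A=\xi_{-2t}$, $\psi=A_\cdot$ and $\zeta=\xi$ in Lemma 6.1. Use (2.3) and the estimate $P_tu(x)=u(x)+O(r^{-3}\sqrt t)$. ∎

**Proof of (b).** Subtracting the two equations (2.3) gives
$$\mathcal Gv(a)=\sum_bq(a,b)E[\chi(a)\xi'(b)+\chi(b)\xi(a)]\ge0 .$$
Apply Lemma 6.1 with $A=\chi_{-2t}$ and $\psi=A_\cdot\setminus\xi$, and use (2.1). For $a$ within distance $r/10$ of $x$,
$$\mathcal Gv=\gamma(u+u')P_tv+O(r^{-2-\delta})P_{2t}v+\mathcal E(r).\tag{6.2}$$

For $\tau=O(t)$, the function $\tau\mapsto P_\tau v(x)$ is therefore nondecreasing up to an error $\mathcal E(r)$. Put $\phi_j=P_{2jt}v(x)$. Integrating (6.2) against $P_\tau$ gives, for each fixed $j$,
$$-\mathcal E(r)\le\phi_{j+1}-\phi_j\le Cr^{-1/2}\phi_{j+2}+\mathcal E(r).$$
Write $\phi_{j+2}$ as $\phi_0$ plus a sum of increments, iterate $k$ times, and use $\phi_j\le1$. For large $r$ this gives $\phi_1-\phi_0\le Cr^{-1/2}\phi_0+C_kr^{-k/2}$.

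Hence both $P_tv(x)$ and $P_{2t}v(x)$ equal $(1+O(r^{-1/2}))v(x)+\mathcal E(r)$. Substitute this in (6.2). ∎

**Proof of (c).** Let $\psi_\tau=A_\tau\setminus\xi_\tau$ and $\bar\psi_\tau=E(\psi_\tau\mid\mathcal F_0)$. Then $\partial_\tau\bar\psi_\tau\le\mathcal G\bar\psi_\tau-k_\tau$, where
$$k_\tau(a)=\sum_bq(a,b)E\big[\psi_\tau(a)\xi_\tau(b)+\psi_\tau(b)\xi_\tau(a)\mid\mathcal F_0\big]\ge0 .$$
For $\tau\ge2t$ and $|a-x|\le r^{0.98}$, Lemmas 6.1 and 2.2 give
$$k_\tau(a)\ge2\gamma u(x)P_t\bar\psi_{\tau-t}(a)-Cr^{-2-\delta}P_\tau A(a)-\mathcal E(r).$$
A walk of duration $s$ from $x$ leaves this region with negligible probability. Also $P_{s-\tau+t}\bar\psi_{\tau-t}\ge\bar\psi_s$. Duhamel's formula therefore yields
$$\big(1+2\gamma u(x)(s-2t)\big)\bar\psi_s(x)\le(1+Csr^{-2-\delta})P_sA(x)+\mathcal E(r).$$
Since $t/s\le r^{-0.1}$ and $su(x)\le Cr^{-0.05}$, this proves (c). ∎

## 7 Proofs of Propositions 4.1 and 4.2

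**Proof of Proposition 4.1.** By Lemma 2.2 and Proposition 2.3(a), the rescaled densities have locally uniform subsequential limits $\tilde V$. Each solves $\Delta\tilde V=\tilde V^2$ off the points $x_j$ and vanishes at infinity.

The density $u_\beta$ lies between the maximum and the sum of the single-source densities. So near $x_j$ it suffices to consider one source. If $\lambda_j=\infty$, Lemma 3.1 gives $\tilde V\sim2|x-x_j|^{-2}$.

Now consider a source of finite rate $\theta=\lambda/(18\gamma n)$ at the origin. Let $G(x)\sim3/(2\pi|x|)$ be the Green function of the walk. Stationarity gives
$$u=\theta(1-u(0))G-G*k,\qquad k(a)=\sum_bq(a,b)E[\xi(a)\xi(b)].$$
Thus $u\le\theta G$, and so $k\le C\min(n^{-2}D^{-2},D^{-4})$. It follows that every limit of $6\gamma n^2u([nx])$ equals
$$\frac{\lambda}{2\pi|x|}+O\big(1+\log^+(1/|x|)\big).$$

In all cases, $\tilde V/V\to1$ at each $x_j$. Since $(1+\epsilon)V$ is a supersolution, the maximum principle gives $\tilde V\le(1+\epsilon)V$. Exchanging the roles of $V$ and $\tilde V$ gives equality. ∎

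**Proof of Proposition 4.2.** Let $U,\tilde U$ be two solutions. The function $U-(1+\epsilon)\tilde U-\epsilon|x-y|^{-1}$ is negative near $z$ and $y$, and vanishes at infinity. It has no positive maximum, because its Laplacian would be positive there. This proves uniqueness.

(a) Let $f$ be the function in the statement and let $f^0=\mathbb N_x[F_{\lambda_1}(L^z)]$. By (H1), (H2) and elliptic estimates, $f$ has locally uniform subsequential limits. They solve the required equation and are at most $K|x-z|^{-p}$.

The potentials in the equations for $f$ and $f^0$ differ by at most $2|x-y|^{-2}$. Hence, uniformly in $\lambda_1,\lambda_2$,
$$\Delta(f^0-f)\ge-C|x-z|^{-p}\qquad\text{for }0<|x-z|<|z-y|/2 .$$
For fixed $\lambda_1$, the difference $f^0-f\le\|F_{\lambda_1}\|_\infty\mathbb N_x(L^y>0)$ is bounded in this region. Since $\Delta|x|^{2-p}=-(p-2)(3-p)|x|^{-p}$, the maximum principle gives $0\le f^0-f\le C|x-z|^{2-p}$, uniformly in $\lambda_1,\lambda_2$. So every limit is asymptotic to $K|x-z|^{-p}$ at $z$. This proves existence and (a).

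(b) The expectation is the function $v$ for the sources
$$\beta=\infty1_{\{[nz]\}}+\lambda(18\gamma n)^{-1}1_{\{[ny]\}},\qquad \beta'=\beta+\infty1_{N([nz])}.$$
Let $\hat u$ and $\hat v\ge v$ be the corresponding functions without the source at $[ny]$. By Theorem 1.2, Propositions 2.3(b) and 4.1, and the difference estimate, $n^pv([nx])$ has locally uniform subsequential limits. They solve the equation and are at most $c_*|x-z|^{-p}$.

Translate $[nz]$ to the origin. For $|x|\le cn$, both $u-\hat u$ and $\hat v-v$ lie in $[0,Cn^{-2}]$, by Lemma 2.2 for the source at $[ny]$. Lemma 3.1 and Proposition 2.3(b) give, for $r_0\le|x|\le cn$,
$$\big(\tfrac23|x|^{-2}-\mathcal G\big)(\hat v-v)\le Cn^{-2}|x|^{-p}+C|x|^{-p-2-\delta}.$$
Fix $\epsilon>0$. For suitable $C_1,C_2$ independent of $\epsilon$, the function
$$|x|^{-p}(\epsilon-C_1|x|^{-\delta})+C_2n^{-2}|x|^{2-p}$$
is a supersolution. Choose a fixed $r_1\geq r_0$ with $C_1r_1^{-\delta}\le\epsilon/2$. For large $n$, this function dominates $\hat v-v$ on both boundaries of $\{r_1\le|x|\le cn\}$, and hence inside.

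Let $n\to\infty$ and then $\epsilon\downarrow0$. Every limit is asymptotic to $c_*|x-z|^{-p}$ at $z$, so uniqueness finishes the proof. ∎

## 8 Convergence of the second moments

### 8.1 Preliminaries

For the moment let $z_1,z_2$ be lattice points, possibly equal. Put
$$m=|z_1-z_2|,\qquad Z=N(z_1)\cup N(z_2),\qquad D_i=1\vee|x-z_i|.$$
Let $\xi$ be the cloud of $\infty1_{\{z_1,z_2\}}$. Let $\xi^i$ be the cloud obtained by adding an infinite source on $N(z_i)$. Put $\chi^i=\xi^i\setminus\xi$, with density $v_i$. The quantity we need is
$$w(x)=P(x\in\chi^1\cap\chi^2)=\mathsf P_x(z_1,z_2\in\partial R).$$

All estimates in this subsection are uniform in $z_1,z_2$. Comparison with a single source and Proposition 2.3(b) give
$$v_i\le CD_i^{-p},\qquad \kappa\ge\tfrac23D^{-2}(1-CD^{-\delta}),\qquad \mathcal Gv_i=2\gamma uv_i+O(D^{-p-2-\delta}).\tag{8.1}$$
The differences of $v_i$ are therefore $O(D^{-p-1})$.

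For $s\le D^{1.95}$ and the radial functions $f$ of $D_i$ used below, Taylor's formula gives
$$P_sf=f+\tfrac s6\Delta f+O\big(sD_i^{-2-1/20}f\big).\tag{8.2}$$

Applying Lemma 2.1 to $\xi^i$ and $\xi$ separately bounds the fluctuations of $\chi^i$, averaged at scale $r$, only by $r^{-5/2}$. This exceeds its mean $r^{-p}$. The next lemma overcomes this by tracing $\chi^i$ back to a smaller radius, where an average over time is available.

**Lemma 8.1.** *Let $r=D(x)$ and $\sigma=r^{1.99}$. Then $\|P_\sigma\chi^i_0(x)\|_2\le v_i(x)+o(r^{-p})$ as $r\to\infty$.*

**Proof.** Drop the index $i$ from $\chi^i,v_i$. Set
$$\rho=r^{0.88},\qquad s=r^{1.7},\qquad J=\lceil r^{0.4}\rceil,\qquad O=\{D>\rho\},\qquad\epsilon=\delta/2\le0.01 .$$
Define
$$g_0=p_\sigma(x,\cdot),\qquad g_{j+1}=P_s\big(1_O(1-s\kappa)g_j\big).$$
Then $0\le g_j\le p_{\sigma+js}(x,\cdot)$. For $j\le J$, the mass of $g_j$ on $\{D>r^{1.06}\}$ is $\mathcal E(r)$. On the rest of $O$, Proposition 2.3(c) applies with this $s$.

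*Step 1: bounds on $g_j$.* Since $\frac32\cdot\frac52<4$, (8.1) and (8.2) give $(1-s\kappa)P_sD_l^{3/2}\le D_l^{3/2}$ on $O$, for $l=1,2$. By induction,
$$1_O(1-s\kappa)g_j\le C\sigma^{-3/2}(D_l/r)^{3/2}.$$
Applying $P_s$ once more,
$$\sup_{O^c}g_j\le C\sigma^{-3/2}(\rho/r)^{3/2}=Cr^{-3.165}.\tag{8.3}$$

Similarly, $H=\sum_lD_l^{-p+\epsilon}$ satisfies $(1-s\kappa)P_sH\le(1-csD^{-2})H$ on $O$. Telescoping $\langle g_j,H\rangle$ gives
$$\sup_j\langle g_j,D^{-p}\rangle+\sum_j\big\langle g_j,\,D^{-p}(1_{O^c}+sD^{-2}1_O)\big\rangle\le Cr^{-p+\epsilon}.\tag{8.4}$$

*Step 2: decomposition.* Put
$$Y_j=\langle\chi_{-js},g_j\rangle,\qquad I_j=\langle\chi_{-js},g_j1_{O^c}\rangle,\qquad M_j=Y_j-I_j-E(Y_j-I_j\mid\mathcal F_{-(j+1)s}).$$
Proposition 2.3(c), with $A=\chi_{-(j+1)s}$, gives $Y_j\le I_j+M_j+Y_{j+1}+\mathcal E(r)$. The error can be taken bounded, so it is also negligible in $L^2$. Hence
$$0\le Y_0\le S+\sum_{j<J}M_j+\mathcal E(r),\qquad S=\sum_{j<J}I_j+Y_J.\tag{8.5}$$

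By (8.1) and the difference bounds for $u$ and $v$, we have $(1-s\kappa)P_sv-v=O(sD^{-p-2-\delta})$ on $O$. So (8.4) gives
$$ES-EY_0=\sum_{j<J}\big\langle g_j1_O,(1-s\kappa)P_sv-v\big\rangle=O(\rho^{-\delta}r^{-p+\epsilon})=o(r^{-p}).$$
Also $EY_0=P_\sigma v(x)=v(x)+o(r^{-p})$. It remains to show that each random term in (8.5) has variance $o(r^{-2p})$.

*Step 3: the martingale term.* Let $A$ and $B$ be the sets $\chi$ and $\xi$ at the start of a time block. Apart from recent births, $\chi$ equals $A_s-A_sB_s$ on $O$ at the end of the block. Given the past, both fields on the right are negatively associated, with means at most $P_sA$. Therefore
$$EM_j^2\le4\langle P_sv,g_j^21_O\rangle+\mathcal E(r)\le C(\sigma+js)^{-3/2}r^{-p+\epsilon}.$$
The $M_j$ are orthogonal. So their sum has variance at most
$$Cs^{-1}\sigma^{-1/2}r^{-p+\epsilon}=Cr^{-p+\epsilon-2.695}=o(r^{-2p}).$$

*Step 4: the term $S$.* Here write $\chi$ as the difference of two clouds, each of density at most $CD^{-2}$. By Lemma 2.1(a),
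$$\operatorname{Var}Y_J\le C\langle D^{-2},g_J^2\rangle\le C(Js)^{-5/2}\le Cr^{-5.25}=o(r^{-2p}).$$
For the other term, $\sum_{l\ge0}P_{ls}1_{O^c}\le C\rho^2/s$. Lemma 2.1(b), (8.3) and (8.4) then give
$$\operatorname{Var}\sum_jI_j\le C\,\frac{\rho^2}{s}\,r^{-3.165}\sum_j\langle D^{-2},g_j1_{O^c}\rangle\le Cr^{0.06-3.165}\rho^{p-2}r^{-p+\epsilon}\le Cr^{-p-2.59}.$$
This is also $o(r^{-2p})$. ∎

The rate at which particles of $\chi^1$ and $\chi^2$ merge at $a$ is
$$\Lambda(a)=\sum_bq(a,b)E[\chi^1(a)\chi^2(b)+\chi^2(a)\chi^1(b)].$$
Put $\theta=\delta/4$ and $\omega(t)=\min(t^\theta,t^{-\theta})$.

**Lemma 8.2.** *(a) $\Lambda\le2\gamma v_1v_2+o(D^{-2p})$ as $D\to\infty$.*

*(b) For $m$ large and $D\ge m^{1/2}/2$, $\Lambda\le Cm^{2-p}D^{-p-2}\omega(D/m)$.*

**Proof.** Let $D=D(a)$, $\sigma=D^{1.99}$ and $b\sim a$. Apart from recent births, the event $\{a\in\chi^1_0,\ b\in\chi_0^2\}$ requires ancestors in $\chi^1_{-\sigma}$ and $\chi^2_{-\sigma}$ whose paths do not meet. Reverse these paths, and retain the non-meeting condition only during the first $\sqrt\sigma$ time units. By (2.1),
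$$\Lambda(a)\le(2\gamma+o(1))\,\|P_\sigma\chi^1(a)\|_2\,\|P_\sigma\chi^2(a)\|_2+\mathcal E(D).\tag{8.6}$$
Lemma 8.1 now gives (a). It also gives (b) when $D\ge m/10$, since $\theta<p-2$.

Suppose $D<m/10$, with $a$ nearer to $z_1$. We have $\chi^2\subset\hat\chi$, where $\hat\chi$ is defined using the single point $z_2$. Let $\hat\sigma\asymp m^{1.99}$ be the time given by Lemma 8.1 for $\hat\chi$ at $a$.

Near $a$, and apart from recent births, $\hat\chi_0$ is contained in the set of descendants of $\hat\chi_{\sigma-\hat\sigma}$. Apply Lemma 2.1(a) to these descendants, and then Lemma 8.1 to $\hat\chi$. This gives
$$\|P_\sigma\chi^2(a)\|_2^2\le C\big(m^{-2p}+\sigma^{-3/2}m^{-p}\big).$$
So (8.6) yields
$$\Lambda(a)\le CD^{-p}\big(m^{-p}+D^{-1.49}m^{-p/2}\big)+\mathcal E(D).$$
For $m^{1/2}/2\le D\le m$, each term is at most $Cm^{2-p}D^{-p-2}(D/m)^\theta$. ∎

### 8.2 Proof of Proposition 4.3

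Let $s=D(x)^{1.7}$. Apart from recent births, a particle of $\chi^1_s\cap\chi^2_s$ at $x$ descends either from $\chi^1_0\cap\chi^2_0$ or from a merger during $[0,s]$. By Proposition 2.3(c),
$$w(x)\le(1-s\kappa(x))P_sw(x)+\int_0^sP_\tau\Lambda(x)\,d\tau+\mathcal E(D).\tag{8.7}$$
For large $D$ we have $0<s\kappa<1$, so (8.7) obeys the maximum principle.

*The uniform bound.* Let $m$ be large. Put
$$h(t)=\frac{t^\theta}{1+t^\theta},\qquad \Phi=m^{2-p}\sum_iD_i^{-p}h(D_i/m).$$
The function $h$ is concave, and $th'(t)\asymp\omega(t)$. Since $p(p-1)=4$,
$$\big(4|x|^{-2}-\Delta\big)\big(|x|^{-p}h(|x|/m)\big)\ge c|x|^{-p-2}\omega(|x|/m).$$
On $\{D\ge m^{1/2}\}$ we have $D\ge cD_i^{1/2}$. So the errors from (8.1) and (8.2) are $O(D_i^{-\delta/2}h)=o(\omega)$ on this scale. Hence
$$\Phi-(1-s\kappa)P_s\Phi\ge c\,s\,m^{2-p}D^{-p-2}\omega(D/m)\qquad\text{on }\{D\ge m^{1/2}\}.$$
On $\{D<m^{1/2}\}$ we have $w\le v_1\wedge v_2\le Cm^{-p}\le C\Phi$. Also $w\to0$ at infinity. Lemma 8.2(b) and (8.7) therefore give
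$$w\le C\Phi\quad\text{on }\mathbb Z^3.\tag{8.8}$$

Now return to macroscopic points $z_1,z_2$, and apply the above to $[nz_1],[nz_2]$. By definition,
$$\mathbb N^n[b_n(z_1)b_n(z_2)]=\frac{K^2}{6\gamma c_*^2}\,n^{2p-2}w(0).\tag{8.9}$$
By (8.8), $w(0)\le Cm^{2-p}n^{-p}$ for large $m$. For bounded $m$ we have $w(0)\le Cn^{-p}$ by Theorem 1.2. This proves the second assertion of the proposition.

*The sharp bound.* Fix $z_1\ne z_2$ and $\epsilon>0$. Let $\Psi(x)=\sum_i|x-z_i|^{-p+\theta/2}$. Since $V\ge2|x-z_i|^{-2}$, we have $(V-\frac12\Delta)\Psi>0$. Put
$$\bar w(x)=1\wedge n^{2-2p}\big(6\gamma c_*^2W+\epsilon\Psi\big)(x/n),\qquad \Omega=\{n/M\le D\le Mn\}.$$
By (8.8), we can choose $M$ so large that $0\in\Omega$ and $w\le\bar w$ off $\Omega$, for all large $n$.

Propositions 4.1 and 4.2 show that $n^2\kappa\to V/3$ and $n^pv_i\to c_*U_i$, locally uniformly after rescaling. Here $U_i$ is the function in (H3), by Proposition 4.2(a). Using $\frac12\Delta W=VW-U_1U_2$, we obtain on $\Omega$
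$$\bar w-(1-s\kappa)P_s\bar w\ge s\,n^{-2p}\big(2\gamma c_*^2(U_1U_2)(x/n)+c-o(1)\big),$$
where $c>0$ depends on $\epsilon$ and $M$. By Lemma 8.2(a), the right side exceeds the last two terms of (8.7) for large $n$. Hence $w\le\bar w$.

Evaluate at the origin, use (8.9), and let $\epsilon\downarrow0$. ∎
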